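\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\makeatletter \@addtoreset{equation}{section}\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\title{\bf Wallach sets of hyperbolic polynomials and positivity of
$\alpha$-permanents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\begin{minipage}[t]{4in}\small{ABSTRACT:
Let $p$ be a hyperbolic polynomial in $n$ variables. We prove that
$p^{-\alpha}$ is completely monotone on the hyperbolicity cone for every real
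$\alpha\geq100n$, whatever the degree and the coefficients of $p$. The Lorentz
form requires $\alpha\geq(n-2)/2$. Thus the positivity conjecture of
Micha\l{}ek, Sturmfels, Uhler and Zwiernik holds with an exponent of the best
possible order. We also prove that the $\alpha$-permanent of a positive
semidefinite $N\times N$ matrix is non-negative for $\alpha\geq3\sqrt N$.}
\end{minipage}
\end{center}

\bigskip
\begin{center}\begin{minipage}[t]{4in}\small{\centerline{Table of contents}

1. Introduction

2. Hyperbolic polynomials and their tube domains

$\hspace{5mm}$ 2.1 Basic definitions

$\hspace{5mm}$ 2.2 A boundary integral for the Riesz kernel

$\hspace{5mm}$ 2.3 Estimates of the exponent

3. A positivity property

$\hspace{5mm}$ 3.1 Formulation

$\hspace{5mm}$ 3.2 An imaginary shift of the Gaussian measure

$\hspace{5mm}$ 3.3 A shift which cancels the phase

$\hspace{5mm}$ 3.4 A lower bound for oscillatory integrals

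$\hspace{5mm}$ 3.5 Proof of the positivity property

4. The determinant and $\alpha$-permanents

$\hspace{5mm}$ 4.1 Formulation

$\hspace{5mm}$ 4.2 The Faraut--Kor\'anyi expansion

$\hspace{5mm}$ 4.3 Removal of a column

$\hspace{5mm}$ 4.4 Proof of the bound for $\alpha$-permanents

5. Some consequences

References}
\end{minipage}
\end{center}

\bigskip

\section{Introduction}

The simplest case of our subject is Euler's integral
\begin{equation}\label{euler}
x^{-\alpha}=\frac1{\Gamma(\alpha)}\int_0^\infty e^{-x\xi}\,\xi^{\alpha-1}d\xi,
\qquad x>0,\quad\alpha>0.
\end{equation}
The density on the right is positive. Consequently the derivatives of
$x^{-\alpha}$ alternate in sign, and $(z+\overline w)^{-\alpha}$ is a positive
definite kernel on the right half-plane. For $\alpha>1$ this kernel belongs to
a weighted Bergman space.

A smooth function $f$ on an open convex cone $\Omega\subset\R^n$ is called
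{\it completely monotone} if
$$(-1)^k\partial_{u_1}\cdots\partial_{u_k}f\geq0\quad\text{on }\Omega
\qquad\text{for all }k\geq0,\ u_1,\ldots,u_k\in\Omega.$$
Equivalently, $f$ is the Laplace transform of a positive measure on the dual
cone (see \cite{SS}). For a polynomial $p$ which is positive on $\Omega$, we
call
$$W(p)=\{\alpha\geq0\,|\,p^{-\alpha}\text{ is completely monotone on }\Omega\}$$
the {\it Wallach set} of $p$. By (\ref{euler}), $W(x)=[0,\infty)$.

In several variables small exponents may be excluded. For the determinant of
Hermitian $r\times r$ matrices the Wallach set is
$\{0,1,\ldots,r-1\}\cup(r-1,\infty)$, and for the Lorentz form one has
\begin{equation}\label{lorentz}
W(x_1^2-x_2^2-\ldots-x_n^2)=\{0\}\cup\Big[\frac{n-2}2,\infty\Big),\qquad n\geq3.
\end{equation}
Both are cases of a theorem of S.~Gindikin \cite{Gi} on symmetric cones; see
also \cite{SS}. J.~Faraut and A.~Kor\'anyi \cite{FK} obtained such sets by
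comparing the kernel with the Fock kernel on each irreducible space of
polynomials. D.~Shklyarov and G.~Zhang \cite{SZ} carried this method over to
the quantum matrix ball. They work with integrals over the Shilov boundary and
compare them with the Fock inner product, for which differentiation is adjoint
to multiplication. They also use the fact that the determinant operator removes
one column from the Young diagram of a component.

Determinants and Lorentz forms are examples of hyperbolic polynomials. If a
negative power of a homogeneous polynomial is completely monotone on a cone,
then the polynomial has no zeros in the tube over the cone, so it is
hyperbolic. A.~Scott and A.~Sokal \cite{SS} asked about the converse.
M.~Micha\l{}ek, B.~Sturmfels, C.~Uhler and P.~Zwiernik \cite{MSUZ} conjectured
that $W(p)\neq\{0\}$ for every hyperbolic $p$, and K.~Kozhasov, M.~Micha\l{}ek
and B.~Sturmfels \cite{KMS} proved this for the elementary symmetric
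polynomials. The best general result we know of is a proof of the conjecture,
by a saddle point estimate, for exponents beyond a constant multiple of
$n^2$.\footnote{We recall this from a 2026 preprint, by D.~Wei, with the bound
$4096n^2$. The reference is quoted from memory and has not been checked.
Nothing below depends on it, and we claim no priority for the qualitative form
of the conjecture or for the use of the saddle point.} Together with
(\ref{lorentz}), this leaves the true order of the threshold undecided between
$n$ and $n^2$.

The present paper determines the order. We prove that
\begin{equation}\label{main}
[100n,\infty)\subset W(p)
\end{equation}
for every hyperbolic polynomial $p$ in $n$ variables. By (\ref{lorentz}), only
the constant can be improved.

We start from an integral over the Shilov boundary and compare
it with a Gaussian one. A general hyperbolic polynomial has no symmetries, so
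Schur's lemma cannot be used for the comparison. We use the
Cameron--Martin--Girsanov formula, with an
imaginary shift. The shift is random and is chosen so that the integrand loses
its phase. Real shifts governed by a Hamilton--Jacobi equation are familiar
from the work of H.~F\"ollmer \cite{Fo} and of M.~Bou\'e and P.~Dupuis
\cite{BD}. The idea of replacing an oscillating weight by a positive measure in
the complex domain appears in physics \cite{Pa}. For determinants, essentially
the same boundary integral was studied by A.~Barvinok and M.~Rudelson
\cite{BR}.

Our second result concerns the determinant itself, where the decomposition by
Young diagrams is available. Here we fix the order $N$ of the derivatives and
let the size of the matrices be arbitrary. The derivatives are
$\alpha$-permanents \cite{VJ}. T.~Shirai \cite{Sh} conjectured that these are
non-negative on Hermitian positive semidefinite matrices for all $\alpha\geq1$.
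P.~Br\"and\'en \cite{Br} showed that this fails for every non-integer $\alpha$
once $N$ is large enough. For a given $N$ the condition $\alpha\geq N-1$ is
sufficient (see \cite{Fr}), and a theorem of T.~Royen \cite{Ro} gives a smaller
multiple of $N$ for real matrices. We know of no sublinear bound in the
literature. We show, by removing columns from Young diagrams, that
$\alpha\geq3\sqrt N$ is sufficient. We do not claim that this order is optimal.

Section 2 collects the facts on hyperbolic polynomials and reduces (\ref{main})
to the positivity of one integral. Section 3 contains the proof of
(\ref{main}). Section 4 treats $\alpha$-permanents and is independent of
Sections 2 and 3. Section 5 lists some applications.

\bigskip

\section{Hyperbolic polynomials and their tube domains}

\subsection{Basic definitions}

A real homogeneous polynomial $p$ of degree $m\geq1$ on $\R^n$ is {\it
hyperbolic} with respect to $e$ if $p(e)>0$ and $t\mapsto p(x+te)$ has only
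real roots for every $x\in\R^n$. Its {\it hyperbolicity cone} $\Omega$ is the
connected component of $\{p\neq0\}$ containing $e$.

We use the following results of L.~G\aa{}rding \cite{Ga}. The cone $\Omega$ is
convex, and $p$ is hyperbolic with respect to every $a\in\Omega$. Hence
\begin{equation}\label{eig}
p(a+tx)=p(a)\prod_{j=1}^m\big(1+t\lambda_j(a;x)\big)
\end{equation}
with real $\lambda_j(a;x)$. The vectors $x$ for which all the $\lambda_j(a;x)$
vanish form the largest linear subspace contained in $\overline\Omega$, and $p$
is invariant under translation by this subspace. If the subspace is zero, $p$
is called {\it complete}. Until the end of this section $p$ is complete.

Fix $a\in\Omega$ and put $P_k(x)=\sum_j\lambda_j(a;x)^k$. For small $x$,
\begin{equation}\label{taylor}
\log p(a-x)=\log p(a)-\sum_{k\geq1}\frac{P_k(x)}k,
\end{equation}
so $P_k$ is a real homogeneous polynomial of degree $k$. The linear form $P_1$
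is the differential of $\log p$ at $a$. The quadratic form $|x|_a^2=P_2(x)$ is
the Hessian of $-\log p$ at $a$, and it is positive definite.

For $k\geq2$ we have $|P_k(x)|\leq|x|_a^k$. By a theorem of S.~Banach
\cite{Ba}, a symmetric multilinear form on a real Hilbert space attains its
norm on the diagonal. Therefore the symmetric $k$-linear form $\widehat P_k$
associated with $P_k$ satisfies
\begin{equation}\label{banach}
|\widehat P_k(x_1,\ldots,x_k)|\leq|x_1|_a\cdots|x_k|_a,\qquad
x_1,\ldots,x_k\in\R^n,\quad k\geq2.
\end{equation}
The case $k=3$ is the self-concordance of $-\log p$, due to O.~G\"uler
\cite{Gu}.

Finally, (\ref{eig}) shows that $a-y\in\Omega$ when $|y|_a<1$, and that
\begin{equation}\label{decay}
|p(a+ix)|^2=p(a)^2\prod_j\big(1+\lambda_j(a;x)^2\big)\geq p(a)^2(1+|x|_a^2).
\end{equation}
In particular $\log p$ extends holomorphically to the tube $\Omega+i\R^n$.

\subsection{A boundary integral for the Riesz kernel}

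Let $\Omega^*=\{\xi\,|\,\langle a,\xi\rangle\geq0\text{ for all }a\in\Omega\}$.
For $\alpha>n$ the {\it Riesz kernel} of $p$ is
\begin{equation}\label{riesz}
q_\alpha(\xi)=(2\pi)^{-n}\int_{\R^n}e^{\langle a+ix,\xi\rangle}
p(a+ix)^{-\alpha}dx,\qquad a\in\Omega.
\end{equation}
The domain of integration is a translate of the Shilov boundary of the tube.
We also put
\begin{equation}\label{Psi}
\Psi_a(z)=\log p(a+iz)-\log p(a)-iP_1(z).
\end{equation}
The next statement is standard (compare \cite{MSUZ}); we include the proof.

\begin{proposition}\label{reduction}
Let $\alpha>n$, and suppose that $\int_{\R^n}e^{-\alpha\Psi_a(x)}dx>0$ for
every $a\in\Omega$. Then $q_\alpha$ is continuous, is positive in the interior
of $\Omega^*$, vanishes outside $\Omega^*$, and
\begin{equation}\label{laplace}
p(z)^{-\alpha}=\int_{\Omega^*}e^{-\langle z,\xi\rangle}q_\alpha(\xi)d\xi,
\qquad z\in\Omega+i\R^n.
\end{equation}
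\end{proposition}

\pf By (\ref{decay}) the integral (\ref{riesz}) converges absolutely and
locally uniformly in $(a,\xi)$. It is therefore continuous in $\xi$, and it is
independent of $a$ by Cauchy's theorem.

If $\xi\notin\Omega^*$, choose $a\in\Omega$ with $\langle a,\xi\rangle<0$.
Using the point $sa$ in (\ref{riesz}) gives
$|q_\alpha(\xi)|\leq Cs^{n-m\alpha}e^{s\langle a,\xi\rangle}$ for all $s>0$.
Hence $q_\alpha(\xi)=0$.

If $\xi$ is interior to $\Omega^*$, the function
$\langle a,\xi\rangle-\alpha\log p(a)$ tends to $+\infty$ at the boundary of
$\Omega$ and at infinity. At its minimum point $a$ we have
$\langle x,\xi\rangle=\alpha P_1(x)$ for all $x$. With this choice of $a$,
$$q_\alpha(\xi)=(2\pi)^{-n}e^{\langle a,\xi\rangle}p(a)^{-\alpha}
\int_{\R^n}e^{-\alpha\Psi_a(x)}dx>0.$$
The interior of $\Omega^*$ is dense in $\Omega^*$, so $q_\alpha\geq0$
everywhere.

For each $a\in\Omega$, the function $x\mapsto p(a+ix)^{-\alpha}$ is thus
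bounded, continuous and integrable, with non-negative Fourier transform. Such a
transform is integrable, and Fourier inversion gives (\ref{laplace}).\epf

\subsection{Estimates of the exponent}

Fix $a\in\Omega$ and choose coordinates in which $|\cdot|_a$ is the Euclidean
norm $|\cdot|$. Write $z=x+iy$, $z\cdot z=\sum z_j^2$, and
\begin{equation}\label{V}
\Psi=\Psi_a,\qquad V(z)=\Psi(z)-\tfrac12\,z\cdot z,\qquad
\psi(x,y)=\im V(x+iy).
\end{equation}
Since $a+iz=(a-y)+ix$, the function $\Psi$ is holomorphic for $|y|<1$. It
satisfies $\Psi(-\overline z)=\overline{\Psi(z)}$. Hence $\psi$ is odd in $x$,
and $\int e^{-\alpha\Psi(x)}dx$ is real. Put
$$g(s)=\frac{s^2}{1-s},\qquad\omega(s)=-\log(1-s)-s,\qquad
\kappa(s)=\frac1{(1-s)^2}-1.$$

\begin{lemma}\label{estimates}
i) If $|x|\leq R$, $|y|\leq\delta$ and $R+\delta<1$, then
$$|\nabla_x\psi(x,y)|\leq\tfrac12\big(g(\delta+R)+g(\delta-R)\big).$$
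ii) If $x\in\R^n$, $|y|\leq1/5$ and $\kappa=\kappa(|y|)$, then $\kappa\leq9/16$
and
$$\tfrac12\log\big(1+(1-\kappa)|x|^2\big)-\omega(|y|)\leq\re\Psi(x+iy)
\leq\tfrac12(1+\kappa)|x|^2.$$
\end{lemma}

\pf i) By (\ref{taylor}) and (\ref{banach}),
$V(z)=-\sum_{k\geq3}(-i)^kP_k(z)/k$ for $|x|+|y|<1$. For a real unit vector $u$
this gives
$$\partial_uV(z)=i\sum_{l\geq2}\sum_{j=0}^l\binom lj\,i^{-j}\,
\widehat P_{l+1}(\underbrace{x,\ldots,x}_j,\underbrace{y,\ldots,y}_{l-j},u).$$
Only even $j$ contribute to the imaginary part. By (\ref{banach}),
$$|\partial_u\psi|\leq\sum_{l\geq2}\ \sum_{j\ \mathrm{even}}\binom lj
R^j\delta^{l-j}=\tfrac12\big(g(\delta+R)+g(\delta-R)\big).$$

ii) Let $b=a-y$. By (\ref{eig}),
$$\re\Psi(x+iy)=\sum_j\big(\log(1-\lambda_j(a;y))+\lambda_j(a;y)\big)
+\tfrac12\sum_j\log\big(1+\lambda_j(b;x)^2\big).$$
The first sum is non-positive, and it equals
$-\sum_{k\geq2}P_k(y)/k\geq-\omega(|y|)$. The second term lies between
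$\frac12\log(1+|x|_b^2)$ and $\frac12|x|_b^2$. Differentiating (\ref{taylor})
twice, we get
$$|x|_b^2=\sum_{k\geq2}(k-1)\widehat P_k(y,\ldots,y,x,x).$$
The term $k=2$ is $|x|^2$. By (\ref{banach}) the remaining terms add up to at
most $\kappa|x|^2$ in absolute value.\epf

None of these bounds involves the degree, the coefficients or the point $a$.

\bigskip

\section{A positivity property}

\subsection{Formulation}

\begin{theorem}\label{positivity}
Let $p$ be a hyperbolic polynomial in $n$ variables with hyperbolicity cone
$\Omega$, and let $\alpha\geq100n$ be real. Then $p^{-\alpha}$ is completely
monotone on $\Omega$. If $p$ is complete, then (\ref{laplace}) holds and
$q_\alpha$ is strictly positive in the interior of $\Omega^*$.
\end{theorem}

The proof is in subsection 3.5; here is its plan. The integral of
$e^{-\alpha\Psi}$ is concentrated where $|x|^2$ is of order $n/\alpha$. When
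$\alpha$ is proportional to $n$, the available bound for the phase
$\alpha\im\Psi$ in that region is of order $n$, so the integrand cannot be
treated as nearly positive. We write the integral as an expectation over
Brownian paths and move the paths in the imaginary direction. A suitable shift
removes the phase on a ball of fixed radius, and the complement of the ball is
estimated in absolute value.

The next three subsections do not use hyperbolicity. In them $\alpha>0$ and
$0<\delta<\delta'$ are fixed, $\Psi$ is holomorphic for $|\im z|<\delta'$, and
\begin{equation}\label{integrable}
\int_{\R^n}\ \sup_{|y|<\delta'}\big|e^{-\alpha\Psi(x+iy)}\big|\,dx<\infty.
\end{equation}
The functions $V$ and $\psi$ are obtained from $\Psi$ as in (\ref{V}).

\subsection{An imaginary shift of the Gaussian measure}

Let $B_t$ be a Brownian motion in $\R^n$ with covariance $(t/\alpha)I$, and let
$B'_t$ be an independent standard Brownian motion in $\R^n$. A {\it control} is
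an $\R^n$-valued process $v_t$, $0\leq t\leq1$, which is progressively
measurable for the filtration of $(B,B')$ and satisfies $|v_t|\leq\delta$. We
write $Y_t=\int_0^tv_sds$. Then
\begin{equation}\label{energy}
|Y_1|^2\leq\int_0^1|v_t|^2dt\leq\delta^2.
\end{equation}

\begin{lemma}\label{shift}
For every control $v$,
$$\Big(\frac\alpha{2\pi}\Big)^{n/2}\int_{\R^n}e^{-\alpha\Psi(x)}dx=
\E\exp\Big(-\alpha V(B_1+iY_1)-i\alpha\int_0^1v\cdot dB
+\frac\alpha2\int_0^1|v|^2dt\Big).$$
\end{lemma}

\pf The left side is $\E e^{-\alpha V(B_1)}$. For $\zeta$ in the strip
$|\im\zeta|<\delta'/\delta$ put
$$Z(\zeta)=\exp\Big(-\alpha\zeta\int_0^1v\cdot dB
-\frac{\alpha\zeta^2}2\int_0^1|v|^2dt\Big),\qquad
G(\zeta)=e^{-\alpha V(B_1+\zeta Y_1)}Z(\zeta).$$
Let $s$ be real. Since $v$ is bounded, Girsanov's theorem
\cite[Section 3.5]{KS} says that $Z(s)$ is a probability density, and that
under this density $B_1+sY_1$ has the original law of $B_1$. Therefore
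$\E G(s)=\E e^{-\alpha V(B_1)}$.

For $\zeta=s+i\tau$ we have $|Z(\zeta)|\leq Z(s)e^{\alpha\tau^2\delta^2/2}$.
The same change of measure gives
$$\E|G(\zeta)|\leq e^{\alpha\tau^2\delta^2/2}\,
\E\sup_{|y|<\delta'}\big|e^{-\alpha V(B_1+iy)}\big|.$$
The last expectation is finite by (\ref{integrable}), because
$$\big|e^{-\alpha V(x+iy)}\big|\,e^{-\alpha|x|^2/2}\leq
\big|e^{-\alpha\Psi(x+iy)}\big|.$$
Thus $\E|G(\zeta)|$ is bounded on the strip. Each realization of $G$ is
holomorphic, so by the mean value inequality the supremum of $|G|$ over a small
disk is integrable. It follows that $\E G(\zeta)$ is holomorphic. It is
constant on the real axis, hence constant, and we may take $\zeta=i$.\epf

The derivative of the identity $\E G(\zeta)=\E G(0)$ at $\zeta=0$ is Gaussian
integration by parts, which is the Fock relation mentioned in the Introduction.

\subsection{A shift which cancels the phase}

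\begin{lemma}\label{cancel}
Let $\psi_0(x,y)$ be a bounded Lipschitz function on $\R^n\times\R^n$. Suppose
that it is odd in $x$ and that its Lipschitz constant in $x$ is at most
$\delta$. Then
$$\inf_v\ \E\Big|\psi_0(B_1,Y_1)+\int_0^1v\cdot dB\Big|=0,$$
where the infimum is taken over all controls.
\end{lemma}

\pf Let $L$ be the Lipschitz constant of $\psi_0$ in $y$, and let
$\varepsilon>0$. Convolution with a radial mollifier gives a function
$\psi_\varepsilon$, bounded with all its derivatives and odd in $x$, such that
$$|\psi_\varepsilon-\psi_0|\leq\varepsilon,\qquad
|\nabla_x\psi_\varepsilon|\leq\delta,\qquad|\nabla_y\psi_\varepsilon|\leq L.$$
On $[0,1]\times\R^n\times\R^n$ consider the terminal value problem
\begin{equation}\label{HJ}
\partial_t\varphi+\mathcal L\varphi=\nabla_x\varphi\cdot\nabla_y\varphi,\qquad
\varphi(1,\cdot)=\psi_\varepsilon,\qquad
\mathcal L=\frac1{2\alpha}\Delta_x+\frac{\varepsilon^2}2\Delta_y.
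\end{equation}

We first solve (\ref{HJ}). The heat semigroup satisfies
$\|\nabla e^{s\mathcal L}f\|_\infty\leq C_\varepsilon s^{-1/2}\|f\|_\infty$.
Duhamel's formula and the contraction principle in $C_b^1$ give a unique
solution on a time interval whose length depends only on $C_\varepsilon$ and on
the supremum of the gradient of the terminal data. Differentiating Duhamel's
formula and using the same estimate shows that this solution is smooth, with
bounded derivatives.

A derivative $w$ of $\varphi$ in any constant direction of $\R^n\times\R^n$
solves the linear equation
$$\partial_tw+\mathcal Lw-\nabla_y\varphi\cdot\nabla_xw
-\nabla_x\varphi\cdot\nabla_yw=0,$$
whose coefficients are bounded. By the maximum principle, $\sup|w|$ does not
exceed its terminal value. Therefore
\begin{equation}\label{grad}
|\nabla_x\varphi|\leq\delta,\qquad|\nabla_y\varphi|\leq L.
\end{equation}
These bounds allow the construction to be repeated in steps of equal length, so
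the solution exists on all of $[0,1]$. The function $-\varphi(t,-x,y)$ also
solves (\ref{HJ}). By uniqueness $\varphi$ is odd in $x$, and
$\varphi(0,0,0)=0$.

Now define $Y$ path by path from the ordinary differential equation
$$\frac{dY_t}{dt}=v_t,\qquad
v_t=-\nabla_x\varphi(t,B_t,Y_t+\varepsilon B'_t),\qquad Y_0=0.$$
The right side is Lipschitz in $Y_t$, and $v$ is a control by (\ref{grad}).
Apply It\^o's formula to $\varphi(t,B_t,Y_t+\varepsilon B'_t)$. The drift is
$\partial_t\varphi+\mathcal L\varphi+\nabla_y\varphi\cdot v$, which vanishes by
(\ref{HJ}). Hence
$$\psi_\varepsilon(B_1,Y_1+\varepsilon B'_1)=-\int_0^1v\cdot dB
+\varepsilon\int_0^1\nabla_y\varphi\cdot dB'.$$
By (\ref{grad}) and It\^o's isometry, the expectation in the statement is at
most $\varepsilon(1+L\sqrt n+L)$. Since $L$ does not depend on $\varepsilon$,
the lemma follows.\epf

The dimension enters this argument only through a term which tends to zero with
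$\varepsilon$. This is the source of the linear bound.

\subsection{A lower bound for oscillatory integrals}

Put
$$A_+(x)=\max_{|y|\leq\delta}\re\Psi(x+iy),\qquad
A_-(x)=\min_{|y|\leq\delta}\Big(\re\Psi(x+iy)-\frac{\delta^2-|y|^2}2\Big).$$

\begin{proposition}\label{lower}
Suppose that $\psi$ is odd in $x$, and that $|\nabla_x\psi|\leq\delta$ for
$|x|\leq R$, $|y|\leq\delta$. Then
$$\re\int_{\R^n}e^{-\alpha\Psi(x)}dx\geq\int_{|x|\leq R}e^{-\alpha A_+(x)}dx
-\int_{|x|>R}e^{-\alpha A_-(x)}dx.$$
\end{proposition}

\pf Let $\pi_R$ and $\pi_\delta$ be the nearest point projections onto the
closed balls of radii $R$ and $\delta$ about the origin. They are odd and
$1$-Lipschitz. So $\psi_0(x,y)=\psi(\pi_Rx,\pi_\delta y)$ satisfies the
hypotheses of Lemma \ref{cancel}. For a control $v$ put
$$\theta=\psi_0(B_1,Y_1)+\int_0^1v\cdot dB.$$

The random variable on the right side of Lemma \ref{shift} has modulus
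$$M=\exp\Big(\frac\alpha2|B_1|^2-\alpha\re\Psi(B_1+iY_1)
+\frac\alpha2\Big(\int_0^1|v|^2dt-|Y_1|^2\Big)\Big).$$
By (\ref{energy}),
\begin{equation}\label{modulus}
e^{-\alpha A_+(B_1)}\leq Me^{-\alpha|B_1|^2/2}\leq e^{-\alpha A_-(B_1)}.
\end{equation}
On the event $|B_1|\leq R$ we have $\psi_0(B_1,Y_1)=\psi(B_1,Y_1)$, so the
random variable equals $Me^{-i\alpha\theta}$. On this event $M$ is bounded by a
constant $C_0$ independent of $v$, and the real part is at least
$M-\alpha C_0|\theta|$. On the complementary event the real part is at least
$-M$.

Take expectations, using (\ref{modulus}) and the density
$(\alpha/2\pi)^{n/2}e^{-\alpha|x|^2/2}$ of $B_1$. We obtain the required
inequality up to an error $(2\pi/\alpha)^{n/2}\alpha C_0\,\E|\theta|$. Lemma
\ref{cancel} makes this error arbitrarily small.\epf

\subsection{Proof of the positivity property}

We now prove Theorem \ref{positivity}. Passing to the quotient by the largest
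subspace in $\overline\Omega$ does not increase $n$, so we may assume that $p$
is complete. Formula (\ref{laplace}) with $q_\alpha\geq0$ implies complete
monotonicity, by differentiation under the integral sign. By Proposition
\ref{reduction}, it remains to show that $\int e^{-\alpha\Psi_a}dx>0$ for each
$a\in\Omega$.

Use the coordinates of subsection 2.3 and take
$$R=0.24,\qquad\delta=0.1,\qquad\delta'=0.2.$$
Condition (\ref{integrable}) follows from Lemma \ref{estimates} ii), as
$\alpha>n$. By Lemma \ref{estimates} i), for $|x|\leq R$ and $|y|\leq\delta$,
$$|\nabla_x\psi|\leq\frac12\Big(\frac{0.34^2}{0.66}+\frac{0.14^2}{1.14}\Big)
<0.097<\delta.$$
Thus Proposition \ref{lower} applies.

We have $\kappa(0.1)<1/4$ and $\omega(0.1)<0.0054$, and $\omega(s)-s^2/2$ is
increasing on $[0,1)$. So Lemma \ref{estimates} ii) yields
$$A_+(x)\leq\tfrac58|x|^2,\qquad
A_-(x)\geq\tfrac12\log\big(1+\tfrac34|x|^2\big)-0.0054.$$
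Let $b_n$ be the volume of the unit ball. Keeping only the points with
$|x|\leq R/3=0.08$, we get
\begin{equation}\label{good}
\int_{|x|\leq R}e^{-\alpha A_+}dx\geq b_n(R/3)^ne^{-0.004\alpha}.
\end{equation}

For the second integral, note that $\frac34R^2=0.0432$, and put
$\eta=0.0432/1.0432>0.04$. If $|x|=Rs$, the inequality between the arithmetic
and geometric means gives
$$1+\tfrac34|x|^2=1.0432\,(1-\eta+\eta s^2)\geq1.0432\,s^{2\eta}.$$
Since $\frac12\log1.0432>0.0211$ and $\alpha\eta>4n$,
\begin{equation}\label{bad}
\int_{|x|>R}e^{-\alpha A_-}dx\leq e^{-0.0157\alpha}\,nb_nR^n
\int_1^\infty s^{n-1-\alpha\eta}ds\leq\tfrac13\,b_nR^ne^{-0.0157\alpha}.
\end{equation}
The ratio of the right side of (\ref{bad}) to that of (\ref{good}) is
$$\tfrac13\,3^ne^{-0.0117\alpha}\leq\tfrac13\,(3e^{-1.17})^n<\tfrac13.$$
By Proposition \ref{lower}, the real number $\int e^{-\alpha\Psi_a}dx$ is
positive. Theorem \ref{positivity} is proved.\epf

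\bigskip

\section{The determinant and $\alpha$-permanents}

\subsection{Formulation}

The $\alpha$-permanent of an $N\times N$ matrix $A=(a_{ij})$ is
$$\per_\alpha A=\sum_{\sigma\in S_N}\alpha^{c(\sigma)}\prod_{i=1}^Na_{i\sigma(i)},$$
where $c(\sigma)$ is the number of cycles of $\sigma$.

\begin{theorem}\label{permanent}
Let $A$ be a Hermitian positive semidefinite $N\times N$ matrix, and let
$\alpha\geq3\sqrt N$. Then
$$\per_\alpha A\geq(0.9\,\alpha)^N\prod_{i=1}^Na_{ii}.$$
\end{theorem}

We expand $\per_\alpha A$ over Young diagrams. A negative term must have a long
first column. Removing that column bounds the term by terms of much smaller
submatrices, and this allows an induction.

If some $a_{ii}$ vanishes, so does the $i$-th row, and there is nothing to
prove. After rescaling we may therefore assume that $A$ is the Gram matrix of
unit vectors $u_1,\ldots,u_N\in\mathbb C^N$.

\subsection{The Faraut--Kor\'anyi expansion}

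For $S\subset\{1,\ldots,N\}$ with $|S|=k$, let $A_S$ be the corresponding
principal submatrix and let $u_S=\bigotimes_{i\in S}u_i$. The group $S_k$ acts
on $(\mathbb C^N)^{\otimes k}$, and
$$\per_\alpha A_S=\langle u_S,J_ku_S\rangle,\qquad
J_k=\sum_{\sigma\in S_k}\alpha^{c(\sigma)}\sigma.$$
By a theorem of A.~Jucys \cite{Ju},
\begin{equation}\label{jucys}
J_{k+1}=J_k\Big(\alpha+\sum_{j=1}^k(j,k+1)\Big),
\end{equation}
and $J_k$ acts on the isotypic component of a partition $\lambda$ of $k$ as the
scalar
$$(\alpha)_\lambda=\prod_{(i,j)\in\lambda}(\alpha+j-i).$$
Let $\Pi_\lambda$ be the orthogonal projection onto this component, and put
$w_\lambda(S)=\|\Pi_\lambda u_S\|^2$. Then
\begin{equation}\label{FK}
\per_\alpha A_S=\sum_\lambda(\alpha)_\lambda\,w_\lambda(S).
\end{equation}
This is the multilinear part of the expansion of the kernel
$\det(1-\mathbf z\mathbf w^*)^{-\alpha}$ used in \cite{FK,SZ}.

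Let $F_+(S)$ be the sum of the positive terms in (\ref{FK}), and let $F_-(S)$
be the sum of the absolute values of the negative terms. Thus
$F_+(\emptyset)=1$ and $F_-(\emptyset)=0$. A term can be negative only if
$\lambda$ has more than $\alpha+1$ rows.

\begin{lemma}\label{add}
For $i\notin S$,
$$F_+(S\cup\{i\})\geq\per_\alpha A_{S\cup\{i\}}\geq\alpha F_+(S)-(\alpha+N)F_-(S).$$
\end{lemma}

\pf The first inequality is clear. Let $D$ be the sum, over the $k$ tensor
factors, of the orthogonal projection onto $u_i$ acting in that factor. Then
$0\leq D\leq N$, and $D$ commutes with $S_k$. By (\ref{jucys}),
$$\per_\alpha A_{S\cup\{i\}}=\langle u_S,J_k(\alpha+D)u_S\rangle
=\sum_\lambda(\alpha)_\lambda\,
\langle\Pi_\lambda u_S,(\alpha+D)\Pi_\lambda u_S\rangle.$$
Each of the inner products in the sum lies between $\alpha w_\lambda(S)$ and
$(\alpha+N)w_\lambda(S)$.\epf

\subsection{Removal of a column}

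The following lemma plays the role of the shift $\mathbf k\mapsto\mathbf k-1$
in \cite{SZ}. Comparisons of this kind, through Pieri's rule, are also familiar
from the work of T.~Pate on immanants \cite{Pate}.

\begin{lemma}\label{column}
Let $\lambda$ be a partition of $k=|S|$ with exactly $j>\alpha$ rows, and let
$\mu$ be $\lambda$ without its first column. Then
$$|(\alpha)_\lambda|\,w_\lambda(S)\leq2^{j-\alpha}
\sum_{T\subset S,\ |T|=j}|(\alpha)_\mu|\,w_\mu(S\setminus T).$$
\end{lemma}

\pf Let $l_i=\lambda_i+j-i$, $1\leq i\leq j$, be the hook lengths in the first
column of $\lambda$. They are distinct positive integers. Consider
$$C=\sum_{T\subset S,\ |T|=j}\mathrm{Alt}_T\otimes\Pi_\mu,$$
where $\mathrm{Alt}_T$ is the antisymmetrizer of the factors in $T$ and
$\Pi_\mu$ acts on the other factors. This is a sum of orthogonal projections,
and it is central in the group algebra of $S_k$.

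Write $f^\lambda$ for the dimension of the irreducible representation
$\lambda$. By Pieri's rule \cite[Chapter I]{Mac}, each summand of $C$ has trace
$f^\mu$ in that representation. By the hook length formula, $C$ acts there as
the scalar
$$\binom kj\frac{f^\mu}{f^\lambda}=\frac{l_1\cdots l_j}{j!}.$$
On the other hand,
$\langle u_T,\mathrm{Alt}_Tu_T\rangle=\det A_T/j!\leq1/j!$ by Hadamard's
inequality. Since $C\geq0$ on every isotypic component, evaluating $C$ on $u_S$
gives
\begin{equation}\label{w}
l_1\cdots l_j\,w_\lambda(S)\leq\sum_{T\subset S,\ |T|=j}w_\mu(S\setminus T).
\end{equation}

Put $d=j-\alpha>0$. Then
$$(\alpha)_\lambda=(\alpha)_\mu\prod_{i=1}^j(\alpha+\lambda_i-i)
=(\alpha)_\mu\prod_{i=1}^j(l_i-d).$$
A quotient $|l-d|/l$ exceeds $1$ exactly when $l<d/2$. If $h$ is the number of
positive integers less than $d/2$, it follows that
$$\prod_{i=1}^j\frac{|l_i-d|}{l_i}\leq\prod_{l=1}^h\frac{\lceil d\rceil-l}l
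=\binom{\lceil d\rceil-1}h\leq2^d.$$
Together with (\ref{w}), this proves the lemma.\epf

\subsection{Proof of the bound for $\alpha$-permanents}

Put $\varepsilon=\alpha/(10(\alpha+N))<0.1$. We claim that
\begin{equation}\label{claim}
F_-(S)\leq\varepsilon F_+(S)\qquad\text{for all }S.
\end{equation}
Whenever (\ref{claim}) holds for a set $S$, Lemma \ref{add} gives
\begin{equation}\label{growth}
F_+(S\cup\{i\})\geq\per_\alpha A_{S\cup\{i\}}\geq0.9\,\alpha F_+(S),
\qquad i\notin S.
\end{equation}
Theorem \ref{permanent} then follows by adding the indices one at a time.

If $N\leq\alpha+1$, there are no negative terms and (\ref{claim}) is trivial.
Otherwise $\alpha^2\geq9N>9\alpha$, so $\alpha>9$, and we argue by induction on
$|S|$. Suppose that (\ref{claim}) holds for the proper subsets of $S$. By
(\ref{growth}), for non-empty $T\subset S$,
$$F_+(S\setminus T)+F_-(S\setminus T)\leq1.1\,(0.9\,\alpha)^{-|T|}F_+(S).$$
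For a fixed number of rows $j$, the map $\lambda\mapsto\mu$ of Lemma
\ref{column} is injective. Summing that lemma over the negative terms, we find
$$F_-(S)\leq1.1\,F_+(S)\sum_{j>\alpha+1}2^{j-\alpha}\binom Nj(0.9\,\alpha)^{-j}.$$
For $j>\alpha$,
$$\binom Nj(0.9\,\alpha)^{-j}\leq\Big(\frac{eN}{0.9\,\alpha^2}\Big)^j
\leq\Big(\frac e{8.1}\Big)^j\leq0.34^{\,j}.$$
Therefore
$$F_-(S)\leq1.1\cdot\frac{0.68}{0.32}\cdot0.34^{\,\alpha}F_+(S)
\leq2.4\cdot0.34^{\,\alpha}F_+(S).$$
Finally, $N\leq\alpha^2/9$ gives $\varepsilon\geq(10+10\alpha/9)^{-1}$, and this
exceeds $2.4\cdot0.34^{\,\alpha}$ for $\alpha\geq9$. This proves (\ref{claim})
and Theorem \ref{permanent}.\epf

\bigskip

\section{Some consequences}

Let $\alpha_n$ be the infimum of those $\alpha$ for which
$[\alpha,\infty)\subset W(p)$ for every hyperbolic polynomial $p$ in $n$
variables. Theorem \ref{positivity} and (\ref{lorentz}) give the order of this
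number.

\begin{corollary}
For $n\geq3$ one has $(n-2)/2\leq\alpha_n\leq100n$.
\end{corollary}

The exact value of $\alpha_n$ remains open. The next statement extends the
half-line of parameters in \cite{FK} to tube domains without symmetry.

\begin{corollary}
Let $p$ be a complete hyperbolic polynomial in $n$ variables.

i) For $\alpha\geq100n$, the kernel $p(z+\overline w)^{-\alpha}$ is positive
definite on $\Omega+i\R^n$.

ii) For every integer $k\geq100n$, the operator $p(\partial)^k$ has a
continuous fundamental solution which is supported in $\Omega^*$ and is
positive in the interior of $\Omega^*$.
\end{corollary}

\pf By (\ref{laplace}), $p(z+\overline w)^{-\alpha}$ is the inner product of
$e^{-\langle z,\cdot\rangle}$ and $e^{-\langle w,\cdot\rangle}$ in
$L^2(q_\alpha d\xi)$. This proves i). The Laplace transform of the distribution
$p(\partial)^kq_k$ is $p(z)^kp(z)^{-k}=1$, which proves ii).\epf

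In the setting of Scott and Sokal the result reads as follows.

\begin{corollary}
Let $P$ be a real homogeneous polynomial in $n$ variables which is positive on
$(0,\infty)^n$ and has no zeros with $\re z_1>0,\ldots,\re z_n>0$. Then
$P^{-\alpha}$ is completely monotone on $(0,\infty)^n$ for all
$\alpha\geq100n$.
\end{corollary}

\pf Let $e=(1,\ldots,1)$. If $x$ is real and $t$ is not, then one of the two
vectors $\pm i(x+te)$ has coordinates with positive real parts. So
$P(x+te)\neq0$ by homogeneity. Thus a non-constant $P$ is hyperbolic with
respect to $e$, and its cone contains $(0,\infty)^n$. Apply Theorem
\ref{positivity}.\epf

Finally, Theorem \ref{permanent} gives monotonicity of finite order for
determinants of any size.

\begin{corollary}
Let $X$ be a positive definite Hermitian matrix, and let $U_1,\ldots,U_N$ be
positive semidefinite matrices of the same size. If $\alpha\geq3\sqrt N$, then
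$$(-1)^N\partial_{U_1}\cdots\partial_{U_N}\det(X)^{-\alpha}\geq0.$$
\end{corollary}

\pf By multilinearity we may take $U_i=u_iu_i^*$. Let $A=(u_i^*X^{-1}u_j)$ and
$T=\mathrm{diag}(t_1,\ldots,t_N)$. Then
$\det(X-\sum t_iU_i)=\det X\cdot\det(1-TA)$. The coefficient of $t_1\cdots t_N$
in $\det(1-TA)^{-\alpha}$ is $\per_\alpha A$ (see \cite{VJ}). So the expression
in question equals $\det(X)^{-\alpha}\per_\alpha A$, which is non-negative by
Theorem \ref{permanent}.\epf

\end{document}
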